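\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand*{\QQ}{\mathbb Q}
\newcommand*{\ZZ}{\mathbb Z}
\newcommand*{\RR}{\mathbb R}
\newcommand*{\FF}{\mathbb F}
\newcommand*{\Aff}{\mathbb A}
\newcommand*{\PP}{\mathbb P}
\newcommand*{\Sph}{\mathbb S}
\newcommand*{\Gm}{\mathbb G_m}
\newcommand*{\RP}{\RR P}
\newcommand*{\Cech}{\check C}
\newcommand*{\MGL}{\mathrm{MGL}}
\newcommand*{\MO}{\mathrm{MO}}
\newcommand*{\BP}{\mathrm{BP}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
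\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\coker}{coker}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\title{Vector fields on spheres over fields of arbitrary Stufe}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $x_1,\dots,x_n$ be the coordinate functions on the algebraic sphere
$X_1^2+\dots+X_n^2=1$ over a field $K$ of characteristic $\ne2$. If $K$
has Stufe less than $2n$, then $(x_1,\dots,x_n)$ is the first row of a
matrix of determinant $1$. This is due to Ananyevskiy, Fasel and Levine,
and M\"uller found explicit matrices.

We prove that for all other fields such a matrix exists only when
$n=2,4,8$. We also determine the maximal number of independent vector
fields on the sphere in terms of the classical Adams spectral sequence,
apart from two values of the Stufe when $n$ is a power of $2$. This number
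can lie strictly between the real and the complex answer. For instance,
the $47$-sphere has $47$, $15$ or $8$ independent vector fields according
as the Stufe is less than, equal to, or greater than $128$.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{The completion problem in $n$ variables}
Let $K$ be a field of characteristic $\ne2$, let $n\ge2$, and let
\[
K[x]=K[X_1,\dots,X_n]/(X_1^2+\dots+X_n^2-1)
\]
be the coordinate ring of the sphere $Q\subset\Aff^n_K$. We write $s$ for
the \emph{Stufe} of $K$, the least number of squares with sum $-1$. By
Pfister, $s$ is $\infty$ or a power of $2$, and all these values occur.
Zannier asked the following for $n=3$.

\begin{question}\label{que}
When is $x=(x_1,\dots,x_n)$ the first row of a matrix in $\SL_n(K[x])$?
\end{question}

Ananyevskiy and Levine \cite{AL} proved that for odd $n$ the sphere has a
nowhere vanishing vector field if and only if $s<2n$. For $n=3$ this
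answers Question \ref{que}, and M\"uller \cite[Theorem 1.2]{Mu1} gave an
explicit matrix for $s\le4$. Ananyevskiy and Fasel \cite{AF} then showed
that $s<2n$ is sufficient for every $n$, and M\"uller \cite{Mu2} made this
explicit too. The condition is necessary for odd $n$ by \cite{AL}, and for
$n\equiv2\pmod4$, $n\ge6$, by \cite{AF}. These results leave the case
$4\mid n$ open. We give the full answer.

\begin{theorem}\label{theoA}
The row $x$ is the first row of a matrix in $\SL_n(K[x])$ if and only if
$s<2n$ or $n\in\{2,4,8\}$.
\end{theorem}

\subsection{Independent vector fields}
Let $v(n,K)$ be the largest number of polynomial tangent vector fields on
$Q$ that are linearly independent at every point of $Q(\bar K)$. So $x$
can be completed exactly when $v(n,K)=n-1$. Ananyevskiy and Fasel
\cite{AF} pose the problem of computing this number, for all smooth affine
quadrics.

Define $a$ and $m$ by
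\[
n=2^a\cdot(\text{odd}),\qquad 2^{m-1}<n\le2^m,
\]
and let $\rho(n)=8b+2^c$, where $a=4b+c$ and $0\le c\le3$. The
Hurwitz--Radon matrices give $v(n,K)\ge\rho(n)-1$. If $s=\infty$, equality
holds by Adams' theorem \cite{Ad62} and the Tarski principle. It remains
to treat finite $s\ge2n$, that is, $s=2^{m+j}$ with $j\ge1$.

Let $L$ be the tautological line bundle on $\RP^r$, and let
$\Theta=\Theta_{n,r}$ be the Thom spectrum of the virtual bundle $n-nL$.
For $r<n$ its dual is $D\Theta=\Sigma^{1-n}\RP^{n-1}/\RP^{n-r-2}$
\cite{At}. Let $U\in H^0(\Theta;\FF_2)=H_0(D\Theta;\FF_2)$ be the Thom
class. Using the mod $2$ Adams spectral sequence of $D\Theta$, set
\[
\kappa(n,j)=\max\{\,r\mid U\text{ survives to }E_{j+1}\,\}.
\]
Survival to $E_2$ means that all Steenrod operations of positive degree
vanish on $U$. Survival to $E_{j+1}$ means that in addition
$d_2U=\dots=d_jU=0$.

\begin{theorem}\label{theoB}
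Let $K$ have Stufe $s=2^{m+j}$ with $j\ge1$. Then
\[
v(n,K)=\kappa(n,j),
\]
except in the following two cases, where the stated bounds hold.
\begin{itemize}
\item[(1)] If $n=2^m\ge16$ and $s=2n$, then $n/2-1\le v(n,K)\le n-3$.
\item[(2)] If $n=2^m\ge32$ and $s=4n$, then $n/2-1\le v(n,K)\le n/2$.
\end{itemize}
\end{theorem}

The next theorem turns this into numbers.

\begin{theorem}\label{theoC}
The number $\kappa(n,j)$ depends only on $a$ and $j$, is non-increasing
in $j$, and is at least $\rho(n)-1$. Moreover:
\begin{itemize}
\item[(i)] $\kappa(n,1)=2^a-1$.
\item[(ii)] $\kappa(n,2)=2^{a-1}$ if $a\ge4$.
\item[(iii)] $\kappa(n,j)\ge2^{a-j+1}-1$ if $j\le a$.
\item[(iv)] $\kappa(n,j)\le2^{a-j+1}+2j-3$ if $j\le2^{a-j-1}$, and
$\kappa(32,3)\le15$.
\item[(v)] $\kappa(n,j)=\rho(n)-1$ if $j\ge a+1$ or $a\le3$.
\end{itemize}
\end{theorem}

We note three consequences for fields with $s\ge2n$.
\begin{itemize}
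\item[(a)] If $16\nmid n$, or if $s\ge2^{m+a+1}$, then
$v(n,K)=\rho(n)-1$, as over $\RR$.
\item[(b)] If $16\mid n$, $n$ is not a power of $2$, and $s=2^{m+1}$, then
$v(n,K)=2^a-1>\rho(n)-1$. So the upper bound of Steenrod and Whitehead
\cite{SW} is attained, and Adams' bound fails.
\item[(c)] Each further doubling of the Stufe roughly halves the number of
vector fields, until it is of the order of $\rho(n)$.
\end{itemize}

We do not know the exact value of $v(n,K)$ in the cases (1) and (2). In
case (1) it differs from $\kappa(n,1)=n-1$. Also, our existence proof
does not produce formulas.

\subsection{The method and its sources}
Section \ref{red} reduces the problem to a question in stable motivic
homotopy theory. This follows the reduction of James and Atiyah
\cite{Ja,At} and uses the suspension theorem of Asok, Bachmann and Hopkins
\cite{ABH}, which Gant and Williams \cite{GW} applied to Stiefel varieties
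before. We then discard all varieties over which $-1$ is a sum of few
squares, as in Vishik's theory of isotropic motives \cite{Vi}. The idea
that the class of $-1$ then measures Adams filtration is due to Tanania
\cite{Ta}, who works over real closed fields. In Section \ref{sol} we
prove a truncated version for fields of finite Stufe. Section \ref{proof}
deduces Theorems \ref{theoA} and \ref{theoB}. The purely topological
Theorem \ref{theoC} is proved in the appendix.

\section{Reduction to a stable lifting problem}\label{red}
In Sections \ref{red} and \ref{sol} we assume that $n\ge6$ is even, that
$s=2^{m+j}$ with $j\ge1$, and that
\begin{equation}\label{range}
1\le r\le\min(n-3,\,2^m-6).
\end{equation}
In particular $m\ge3$, and $K$ has characteristic $0$.

\subsection{Notation}
We work in the stable motivic homotopy category $\SH(F)$, where $F=\QQ$ or
$F=K$. Its unit is $\Sph$, duals are denoted by $D$, and $T=S^{2,1}$. For
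a spectrum $Z$ let $\Gamma_qZ$ be the ordinary spectrum of maps
$S^{q,q}\to Z$, and put $\pi_d(Z)_*=\bigoplus_q\pi_d\Gamma_qZ$. Let
$\eta\colon\Gm\to\Sph$ be the Hopf map. Let $\lambda\colon\Sph\to\Gm$ be
given by the point $-1$; this map is often called $\rho$. By Morel
\cite{Mo}, $\pi_0(\Sph)_*=K_*^{MW}(F)$, with $K_c^{MW}$ in weight $q=-c$.

Connectivity refers to Morel's homotopy $t$-structure. We use the
following standard facts. Connectivities add under smash products. The
Thom spectrum of a virtual bundle of rank $d$ on a smooth variety is
$d$-connective. If $Z$ is $d$-connective, then so is each $\Gamma_qZ$, and
$[B_+,Z]=0$ for smooth $B$ of dimension $<d$. A smooth variety $B$ is
dualizable, and $D(B_+)$ is $(-\dim B)$-connective. If $B$ has a rational
point, we identify $\Sigma^\infty B$ with the fibre of $B_+\to\Sph$.

Let $\xi=\mathcal O(1)^n$ on $\PP^r$ and put
$X=X_r=D\Th(\mathcal O^n-\xi)$. Restriction to a point of $\PP^r$ gives
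$p\colon X\to\Sph$. Let $Y=Y_r$ be the fibre of $p$. By Atiyah duality,
\begin{equation}\label{stunted}
X_r\simeq T^{1-n}\wedge\PP^{n-1}/\PP^{n-r-2},\qquad
Y_r\simeq T^{1-n}\wedge\PP^{n-2}/\PP^{n-r-2},
\end{equation}
and restriction to a smaller $r$ collapses bottom cells. So $X$ has the
cells $T^{-r},\dots,T^0$, and $p$ is the projection to the top cell.

\subsection{Stabilization}
The inclusion of $Q$ gives a map
$x\colon\Sigma^\infty Q\to\Sigma^\infty(\Aff^n\setminus0)=\Sigma^{-1}T^n$
in $\SH(K)$. Consider the condition
\begin{equation}\label{stable}
x\text{ lifts along }p\colon\Sigma^{-1}T^n\wedge X\to\Sigma^{-1}T^n.
\end{equation}

\begin{lemma}\label{lem:stable}
If $v(n,K)\ge r$, then \eqref{stable} holds. The converse is true if
$r<n/2$.
\end{lemma}
\begin{proof}
Let $A$ be the affine space of linear maps $K^{r+1}\to K^n$, and let
$V\subset A$ be the open set of injective maps. If $v(n,K)\ge r$, then $x$
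lifts along the first column map $V\to\Aff^n\setminus0$. Evaluation
$A\times\PP^r\to\xi=\Hom(\mathcal O(-1),\mathcal O^n)$ is a surjection of
vector bundles over $\PP^r$, and the image of $V\times\PP^r$ avoids the
zero section. By adjunction we get a map
\[
\theta\colon\Sigma\Sigma^\infty V=A/V\to T^n\wedge X,
\]
and $p\theta$ is induced by the first column map. This proves the first
assertion.

Now let $r<n/2$ and put $c=n-r-1\ge n/2$. We first estimate the cofibre of
$\theta$, using the six operations \cite{Ho17}. Let
$i\colon\Delta=A\setminus V\to A$ and $b\colon A\to\Spec K$. The kernel
$\tilde\Delta\subset A\times\PP^r$ of the evaluation has a proper
projection $\pi\colon\tilde\Delta\to\Delta$. By purity, and since
$b_\sharp$ commutes with proper direct images, $\theta$ is
$b_\sharp i_*$ applied to the unit $\mathbf 1\to\pi_*\mathbf 1$.

Stratify $\Delta$ by the corank $e\ge1$. The $e$-th stratum is smooth of
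codimension $e(c+e)$ in $A$, and over it $\pi$ is a $\PP^{e-1}$-bundle. By
localization and proper base change, the cofibre of $\theta$ is filtered
with one quotient for each $e$. The quotient for $e=1$ is zero. For
$e\ge2$ it is the cofibre of a map between Thom spectra of ranks $e(c+e)$
and $e(c+e)-e+1$. So the cofibre of $\theta$ is $(2c+3)$-connective. As
$\dim Q=n-1<2c+2$, condition \eqref{stable} gives a lift
$\Sigma^\infty Q\to\Sigma^\infty V$ of $x$.

Next we use the class $O(S^{u,q})$ of \cite{ABH}, which consists of the
pointed spaces that become contractible after nullifying $S^{u,q}$. A
Zariski locally trivial fibration with fibre in this class is a colimit of
projections, so it becomes an equivalence after nullification. The variety
$V$ is an iterated fibration with fibres equivalent to
$\Aff^l\setminus0=S^{2l-1,l}$, $l\ge c+1$. Hence $V\in O(S^{2c+1,c+1})$.

By \cite[Theorem 1]{ABH}, if $B\in O(S^{u,q})$ with $u-q\ge2$ and
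$q\ge2$, then the fibre of $B\to\Omega^{2,1}\Sigma^{2,1}B$ lies in
$O(S^{u',2q})$, where $u'=\min(2u-1,u+2q-1)$. Applying this to the
suspensions of $V$ shows that the fibre of
$V\to\Omega^\infty\Sigma^\infty V$ is $(2c-1)$-connective. As
$2c-1\ge\dim Q$, our stable lift comes from a map $Q\to V$ in the unstable
homotopy category. For $\Aff^n\setminus0$ the corresponding fibre is
$(2n-3)$-connective, and $2n-3>\dim Q$. So the composite
$Q\to V\to\Aff^n\setminus0$ is homotopic to $x$.

The tangent bundle of $Q$ is the pullback along $x$ of the universal
quotient bundle of rank $n-1$. On $V$ this bundle has a trivial subbundle
of rank $r$. Therefore its classifying map $Q\to B\GL_{n-1}$ lifts to
$B\GL_{n-1-r}$. Vector bundles of rank $l$ on a smooth affine variety are
classified by homotopy classes of maps to $B\GL_l$ \cite{Mo,AHW}. So the
tangent bundle has a free summand of rank $r$.
\end{proof}

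\subsection{Discarding the points of small Stufe}
Let $W$ be the smooth $\QQ$-variety of $2^{m-1}\times2^{m-1}$ matrices $G$
with $G^tG=-1$. It has a point over a field if and only if the Pfister form
$2^m\langle1\rangle$ is hyperbolic there, that is, if and only if the
field has Stufe $<2^m$. Hence the \v Cech simplicial scheme $\Cech$ of $W$
is equivalent to that of the Pfister quadric of the symbol
$\alpha=\{-1\}^m$. Define $E$ by the cofibre sequence
\[
\Cech_+\to\Sph\to E.
\]
Then $E$ is a connective idempotent commutative ring spectrum. Call a
smooth variety \emph{negligible} if all its residue fields have Stufe
$<2^m$. Smashing with $E$ kills every Thom spectrum over a negligible
variety. Consider the condition
\begin{equation}\label{iso}
\lambda\in\pi_0\Gamma_{-1}E\text{ lifts to }
\pi_0\Gamma_{-1}(E\wedge X)\text{ over }K.
\end{equation}

\begin{lemma}\label{lem:iso}
Let $\chi\colon\Sigma^\infty Q\to Q/(Q\setminus\{-e_1\})\simeq T^{n-1}$ be
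the collapse map.
\begin{itemize}
\item[(a)] $E\wedge\chi$ is an equivalence, and $x=\lambda\wedge\chi$ for a
suitable identification $\Sigma^{-1}T^n\simeq\Gm\wedge T^{n-1}$.
\item[(b)] \eqref{stable} implies \eqref{iso}. The converse is true if
$r\le n-2^{m-1}$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) The closed subvariety $x_1=-1$ of $Q\setminus\{-e_1\}$ is smooth and
negligible. By stereographic projection, its complement is $\Aff^{n-1}$
minus the negligible hypersurface $1+\sum y_i^2=0$. By purity,
$E\wedge(Q\setminus\{-e_1\})_+\simeq E$. So $E\wedge\chi$ is an
equivalence.

Collapsing the complement of the first coordinate axis gives a map
$\Sigma^\infty(\Aff^n\setminus0)\to(\Gm)_+\wedge T^{n-1}$. Its composite
with the projection to $\Gm\wedge T^{n-1}$ is an equivalence. The sphere
meets the axis transversally in $\pm e_1$. The point $1$ is the base point
of $\Gm$, and the point $-1$ contributes $\lambda\wedge\chi$.

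(b) By (a), condition \eqref{iso} is \eqref{stable} smashed with $E$. The
obstruction to \eqref{stable} lies in $[\Sigma^\infty Q,Z]$, where
$Z=\Gm\wedge T^{n-1}\wedge\Sigma Y$ is $(n-r)$-connective. So for the
converse it suffices to prove $[Q_+,\Cech_+\wedge Z]=0$. This follows once
$D(Q_+)\wedge\Cech_+$ is $(1-2^{m-1})$-connective. As $\Cech$ is a colimit
of the $W^l$, $l\ge1$, we may replace $\Cech$ by $W$.

Put $i=n-2^{m-1}$ and $e=2^{m-1}-i$. Over $W$ the sphere is isomorphic to
\[
Q'\colon\quad u_1v_1+\dots+u_iv_i-w_1^2-\dots-w_e^2=1.
\]
So $D(Q_+)\wedge W_+\simeq D(Q'_+)\wedge W_+$ by the projection formula.
The open set $u\ne0$ of $Q'$ is an affine bundle over $\Aff^i\setminus0$.
Its complement is $\Aff^i\times Q''$, with $Q''$ smooth of dimension $e-1$
or empty, and has trivial normal bundle of rank $i$. Thus $D(Q'_+)$ is
built from $\Sph$, $S^{1-2i,-i}$ and $T^{-i}\wedge D(Q''_+)$. All three are
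$(1-i-e)$-connective, and $i+e=2^{m-1}$.
\end{proof}

\section{Solution of the lifting problem}\label{sol}
This section proves the following.

\begin{proposition}\label{prop}
Condition \eqref{iso} holds if and only if $r\le\kappa(n,j)$.
\end{proposition}

\subsection{The algebraic cobordism of $E$}
Let $k_*(F)$ be the quotient of $K_*^M(F)/2$ by the annihilator of
$\alpha$, and write $\lambda$ also for $\{-1\}\in k_1(F)$. A symbol
vanishes exactly when its Pfister form is hyperbolic \cite{OVV}. Hence
\[
\lambda^j\ne0=\lambda^{j+1}\quad\text{in }k_*(K).
\]
Also $k_*(\QQ)=\FF_2[\lambda]$, because $K_i^M(\QQ)/2$ is generated by
$\{-1\}^i\ne0$ for $i\ge3$.

Let $H$ be the mod $2$ motivic Eilenberg--Mac Lane spectrum. We use two
known results.
\begin{itemize}
\item[(V)] For each $d\ge0$, $\pi_d(H\wedge E)_*$ is a free
$k_*(F)$-module of rank one, generated by $1$ if $d=0$. This is
\cite[Theorem 3.5]{Vi}. (The generators are the monomials in classes of
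degrees $d=1,2,4,\dots,2^{m-1}$ that are square-free in all but the last
class.)
\item[(HM)] If $z_1,z_2,\dots$ are polynomial generators of the Lazard
ring, with $z_i\colon T^i\to\MGL$, then $H=\MGL/(2,z_1,z_2,\dots)$.
Moreover $\Sph/\eta\to\MGL$ is an isomorphism on $\pi_0$. See \cite{Ho15}.
\end{itemize}
Taking real points gives a symmetric monoidal functor $\re$ from
$\SH(\QQ)$ to spectra. It satisfies $\re\Gm=S^0$, $\re\lambda=1$,
$\re\MGL=\MO$ and $\re X=D\Theta$. Also $\re E=S^0$, because
$W(\RR)=\emptyset$. It induces maps $\Gamma_qZ\to\re Z$.

Put $M=\MGL\wedge E$ and $N_*=\FF_2[z_i\mid i\ne2^l-1]$, where $z_i$ has
degree $i$.

\begin{lemma}\label{lem:MGL}
For $d\le2^m-3$ we have $\pi_d\Gamma_qM=k_{d-q}(F)\otimes N_d$. If $F=\QQ$
and in addition $q\le d$, then $\pi_d\Gamma_qM\to\MO_d$ is an isomorphism.
\end{lemma}
\begin{proof}
For $0\le l<m$, the projective quadric of dimension $2^l-1$ defined by a
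sum of squares is negligible. So its cobordism class vanishes in $M$. For
$l=0$ this class is $2$. For $l\ge1$ its Milnor number is $2$ modulo $4$,
so we may choose $z_{2^l-1}$ congruent to it modulo $2$. Thus the $m$
elements $2,z_1,z_3,\dots,z_{2^{m-1}-1}$ act as zero on every $M$-module.
By (HM) and (V), $\pi_0(M)_*=k_*(F)$.

Let $B=M/(z_i\mid i\ne2^l-1)$. The quotient of $B$ by these $m$ elements
is a direct sum of $2^m$ suspensions of $B$, and the suspensions shift the
degree $d$ by $0,1,\dots,2^m-1$. By (HM) this quotient has the same $\pi_d$
as $H\wedge E$ for $d\le2^m-2$. So for $1\le d\le2^m-2$ the module
$\pi_d(H\wedge E)_*$ has a direct summand which is the sum of $\pi_d(B)_*$
and a shift of $\pi_0(B)_*=k_*(F)\ne0$. By (V) it is a cyclic graded
module, hence indecomposable. Therefore $\pi_d(B)_*=0$.

Let $y_1,\dots,y_t$ be the generators of $N_*$ of degree $\le2^m-2$, and
put $M_u=M/(y_1,\dots,y_u)$. We claim that
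\[
k_*(F)\otimes\FF_2[y_{u+1},\dots,y_t]\to\bigoplus_d\pi_d(M_u)_*
\]
is surjective for $d\le2^m-2$ and injective for $d\le2^m-3$. For $u=t$ we
have just seen this. If it holds for $u$, then
$\pi_d(M_{u-1})_*\to\pi_d(M_u)_*$ is surjective for $d\le2^m-2$. So the
long exact sequence of $y_u$ breaks into short exact sequences for
$d\le2^m-3$. Induction on $d$ gives the claim for $u-1$. The case $u=0$ is
the first assertion.

The ring $\MO_*$ is generated by the real points of projective spaces and
Milnor hypersurfaces \cite{Mi65}. So $N_d=\pi_d\Gamma_dM\to\MO_d$ is
surjective. Both sides have the same dimension by Thom's theorem. As
$k_*(\QQ)=\FF_2[\lambda]$ and $\re\lambda=1$, the second assertion follows.
\end{proof}

\subsection{Comparison with the Adams spectral sequence}
Let $Z$ be $\Sph$, $X$ or $T^{-r}$. The $i$-th normalized term of the
cosimplicial spectrum $Z\wedge\MGL^{\wedge\bullet+1}$ is
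$Z\wedge\MGL\wedge(\MGL/\Sph)^{\wedge i}$. It is a sum of spectra
$T^l\wedge\MGL$ with $l\ge i-r$. By Lemma \ref{lem:MGL} and \eqref{range},
the spectral sequence of
$\Tot\Gamma_q(E\wedge Z\wedge\MGL^{\wedge\bullet+1})$ has
\begin{equation}\label{E1}
E_1^{i,t}=k_{t-q}(F)\otimes\MO_t\bigl(\re Z\wedge(\MO/S^0)^{\wedge i}\bigr)
\qquad\text{for }t-i\le3.
\end{equation}
For $F=\QQ$ and $t\ge q$, realization identifies this with the $E_1$-term
of the $\MO$-based Adams spectral sequence of $\re Z$. From $E_2$ on, that
is the usual mod $2$ Adams spectral sequence, since $\MO$ is a sum of
Eilenberg--Mac Lane spectra $\Sigma^lH\FF_2$.

Let $E'=E/\lambda^{j+1}\in\SH(\QQ)$. If we replace $E$ by $E'$, then
\eqref{E1} holds with $\FF_2[\lambda]/(\lambda^{j+1})$ in place of
$k_*(\QQ)$.

With $\tau$ denoting Postnikov truncation, put
\begin{align*}
\Phi_F(Z')&=\Tot\,\tau_{\le j-1}\Gamma_{-1}(Z'\wedge\MGL^{\wedge\bullet+1})
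\qquad(Z'\in\SH(F)),\\
\Psi(Z)&=\Tot\,\tau_{\le j-1}(\re Z\wedge\MO^{\wedge\bullet+1}).
\end{align*}
In the cases we use, these towers are finite by connectivity. In
$\Phi_F(E\wedge Z)$ the formula \eqref{E1} only involves $k_c(F)$ for
$c\le j$. So we obtain isomorphisms, natural in $Z$,
\begin{equation}\label{compare}
\pi_0\Phi_\QQ(E'\wedge Z)\cong\pi_0\Phi_\QQ(E\wedge Z)\cong\pi_0\Psi(Z).
\end{equation}
For $Z=\Sph$, the class $\lambda$ corresponds to the image $\iota$ of
$1\in\pi_0S^0$.

\begin{lemma}\label{lem:Psi}
The class $\iota\in\pi_0\Psi(\Sph)$ lifts to $\pi_0\Psi(X)$ if and only if
$r\le\kappa(n,j)$.
\end{lemma}
\begin{proof}
The spectral sequence of $\Psi(Z)$ is the part $t\le j-1$ of the Adams
spectral sequence of $\re Z$. So $\pi_0\Psi(\Sph)$ is a cyclic $2$-group
generated by $\iota$, and its generators are the elements of filtration
$0$. Hence $\iota$ lifts if and only if $U$ is a permanent cycle for
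$\Psi(X)$. The class $d_eU$ has $t=e-1$, so this means
$d_1U=\dots=d_jU=0$.
\end{proof}

For the rest of the section let $R_c=\pi_0\Gamma_{-c}E$, taken over $K$.
The graded ring $R_*$ is a quotient of $K_*^{MW}(K)$. Multiplication by
$\lambda$ raises the degree by one, and multiplication by $\eta$ lowers it
by one. By (HM) and Lemma \ref{lem:MGL}, $R_*/\eta R_*=k_*(K)$.

\subsection{Necessity}
Suppose that \eqref{iso} holds. Then $\lambda$ lifts to
$\pi_0\Phi_K(E\wedge X)$. By \eqref{compare} and Lemma \ref{lem:Psi}, the
next lemma gives $r\le\kappa(n,j)$.

\begin{lemma}
For $Z=X$ and $Z=\Sph$, the base change maps
$\pi_0\Phi_\QQ(E\wedge Z)\to\pi_0\Phi_K(E\wedge Z)$ have left inverses
that are compatible with $p$.
\end{lemma}
\begin{proof}
The graded $\FF_2[\lambda]$-module $k_*(K)$ is killed by $\lambda^{j+1}$,
so it is a direct sum of cyclic graded modules. Let the $\beta$-th summand
have a generator of degree $c_\beta$ and annihilator
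$(\lambda^{i_\beta})$. Exactly one generator has degree $0$, namely $1$.
We give it the index $\beta=0$, so $i_0=j+1$.

For each $\beta$ with $c_\beta\le j$, lift the generator to
$b_\beta\in R_{c_\beta}$, with $b_0=1$. By descending induction on $c$,
every element of $R_c$ with $c\le j+1$ is a $\ZZ[\lambda,\eta]$-linear
combination of the $b_\beta$ and of elements of $R_{j+1}$. Let $P$ be the
set of those $\beta$ with $c_\beta+i_\beta\le j$. Note that $0\notin P$.
For $\beta\in P$ we have $\lambda^{i_\beta}b_\beta\in\eta R_*$, so there is
a homogeneous relation
\begin{equation}\label{rel}
\lambda^{i_\beta}b_\beta=\eta\Bigl(\sum_\gamma f_{\beta\gamma}b_\gamma
+\sum_{g\in R_{j+1}}f_{\beta g}\,g\Bigr)
\end{equation}
with finite sums and coefficients in $\ZZ[\lambda,\eta]$.

We realize these generators and relations in $\SH(\QQ)$. Let $C_0$ be the
sum of spheres $S^{-c,-c}$, one for each $b_\beta$ and one for each
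$g\in R_{j+1}$, where $c$ is the degree. Let $C_1$ be the analogous sum
for the relations \eqref{rel}. Let $C$ be the cofibre of the resulting map
$C_1\to C_0$. The generator $b_0$ gives a map $\Sph\to C$, and over $K$
there is a map $C\to E$ extending the unit.

Since $\eta$ vanishes in $\MGL$, the map $M\wedge C_1\to M\wedge C_0$ is
diagonal with entries $\lambda^{i_\beta}$. So Lemma \ref{lem:MGL} shows
that, for $d\le2^m-3$ and $d-q\le j$, the group $\pi_d\Gamma_q(M\wedge C)$
over $\QQ$ maps isomorphically to $k_{d-q}(K)\otimes N_d$. As in
\eqref{E1}, it follows that
\begin{equation}\label{CK}
\pi_0\Phi_\QQ(E\wedge C\wedge Z)\cong\pi_0\Phi_K(E\wedge Z).
\end{equation}

We now construct a map $C\to E'$ over $\QQ$ that extends the unit. Put
$w=\eta\lambda$. Then $w^{j+1}$ kills the image of $\pi_0(E)_*$ in
$\pi_0(E')_*$. Send each $g$ to $0$, and send $b_\beta$ to
$u_\beta\lambda^{c_\beta}$ with $u_\beta\in\ZZ[w]/(w^{j+1})$. Take $u_0=1$,
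and $u_\beta=0$ for all other $\beta\notin P$. By homogeneity,
\[
\eta f_{\beta\gamma}\lambda^{c_\gamma}
=w\,\phi_{\beta\gamma}\lambda^{c_\beta+i_\beta}
\quad\text{for some }\phi_{\beta\gamma}\in\ZZ[w].
\]
So the relations \eqref{rel} are respected if
$u_\beta=w\sum_\gamma\phi_{\beta\gamma}u_\gamma$ for all $\beta\in P$. As
$w^{j+1}=0$, this system is solved by iteration.

The map $C\to E'$ extends to $E\wedge C\to E'$. Together with \eqref{CK}
and \eqref{compare} it gives the required left inverses.
\end{proof}

\subsection{Sufficiency}
Suppose that $r\le\kappa(n,j)$. We may replace $K$ by a finitely generated
subfield of the same Stufe. Then the powers $I^c$ of the fundamental ideal
of the Witt ring of $K$ vanish for large $c$, and so does $k_c(K)$.

\emph{Step 1: $\lambda^{j+1}=0$ in $R_*$.} The map $\eta$ on
$K^{MW}_{c+1}(K)$ factors through $I^{c+1}$. So $R_c=\eta R_{c+1}=0$ for
large $c$. The form $2^m\langle1\rangle$ defines a map from $\Sph$ to the
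homotopy module $I^{*+m}$. This map extends to $E$, because the form is
hyperbolic at the generic points of $W$.

We obtain $K_*^{MW}$-linear maps $R_c\to I^{c+m}$. They induce the maps
$k_c(K)\to I^{c+m}/I^{c+m+1}$ given by multiplication with $\alpha$, which
are injective \cite{OVV}. On $I^*$, the element $\eta$ acts as the
inclusion. So $R_c\to I^{c+m}$ is injective, by descending induction on
$c$. The image of $\lambda^{j+1}$ is $\pm2s\langle1\rangle=0$, as claimed.

Consequently $E\to E'$ has a left inverse over $K$. Let
$\partial\colon\Sph\to\Sigma Y$ be the boundary map. It now suffices to
show, over $\QQ$, that
\[
o=\partial\lambda\in\pi_{-1}\Gamma_{-1}(E'\wedge Y)
\]
vanishes.

\emph{Step 2: $o$ vanishes after completion.} Write
$Z^\wedge=\Tot(Z\wedge\MGL^{\wedge\bullet+1})$. For $Z$ bounded below this
is the $\eta$-completion \cite{Ma,BO}. For $E'$ and $q=-1$, the terms
\eqref{E1} vanish when $t\ge j$. Hence
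$\pi_0\Gamma_{-1}(E'\wedge Z)^\wedge=\pi_0\Phi_\QQ(E'\wedge Z)$ for
$Z=X,\Sph$. By \eqref{compare} and Lemma \ref{lem:Psi}, $\lambda$ lifts to
$(E'\wedge X)^\wedge$. So $o$ vanishes in $(E'\wedge Y)^\wedge$.

\emph{Step 3: $o=0$.} Projective spaces of even dimension become
contractible after inverting $\eta$ \cite{An}. So by \eqref{stunted},
$\eta$ acts nilpotently on the finite spectrum $Y_r$ when $r$ is even.
Then $E'\wedge Y_r$ is $\eta$-complete, and we are done.

Let $r$ be odd. Then $\partial$ factors through $\Sigma Y_{r+1}$, so $o$
also vanishes after inverting $\eta$. By the fracture square for $\eta$,
the class $o$ comes from $\pi_0\Gamma_{-1}$ of
$(E'\wedge Y_r)^\wedge[\eta^{-1}]$. The cofibre sequence
$T^{-r}\to Y_r\to Y_{r-1}$ identifies this group with
\[
\operatorname{colim}_q\,\pi_0\Gamma_q(E'\wedge T^{-r})^\wedge.
\]
By \eqref{E1}, the $q$-th group is filtered by subquotients of
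$\Ext^{i,i+r}(\FF_2,\FF_2)$ with $q\le i\le q+j$, where $\Ext$ is taken
over the Steenrod algebra. As $r>0$, these groups vanish for large $q$
\cite{Ad66}. Hence $o=0$, and Proposition \ref{prop} is proved.\qed

\section{Proof of Theorems \ref{theoA} and \ref{theoB}}\label{proof}
If $s<2n$, then $x$ can be completed by \cite[Theorem 1.1]{Mu2}. The case
$s=\infty$ was discussed in the introduction. So let $s=2^{m+j}$ with
$j\ge1$, and write $v=v(n,K)$ and $\kappa=\kappa(n,j)$. If $n$ is odd, then
$v=0=\kappa$ by \cite{AL}. If $n\in\{2,4,8\}$, then $v=n-1=\kappa$. We
exclude these cases.

Lemmas \ref{lem:stable} and \ref{lem:iso} and Proposition \ref{prop} show
the following for every $r$ satisfying \eqref{range}:
\begin{equation}\label{sum}
\begin{gathered}
v\ge r\text{ implies }\kappa\ge r,\\
\text{and conversely if }r<n/2\text{ and }r\le n-2^{m-1}.
\end{gathered}
\end{equation}

\subsection{$n$ is not a power of $2$}
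Then $2^a\le n/3$, $2^a\le2^{m-2}$ and $2^a\le n-2^{m-1}$. As
$1\le\kappa<2^a$, we can apply \eqref{sum} to $r=\kappa$ and
$r=\kappa+1$. We get $v=\kappa<n-1$.

\subsection{$n=2^m\ge16$}
Now \eqref{sum} is an equivalence for $r<n/2$, and its first half applies
for $r\le n/2+1$. We use Theorem \ref{theoC}.

If $n=16$ and $j\ge2$, then $\kappa=8=\rho(n)-1$, so $v=8$. If $n\ge32$
and $j\ge3$, then $\kappa<n/2$ by (iv), so $v=\kappa$. If $j=2$, then
$\kappa=n/2$, so $n/2-1\le v\le n/2$. If $j=1$, then $v\ge n/2-1$.

A stably free module of rank one is free, so $v\ne n-2$. Both theorems
therefore follow from the last lemma.

\begin{lemma}
If $n=2^m\ge16$ and $s\ge2n$, then $x$ is not the first row of a matrix in
$\GL_n(K[x])$.
\end{lemma}
\begin{proof}
Let $\bar Q$ be the projective closure of $Q$ and
$Q^\infty=\bar Q\setminus Q$. As $8\mid n$, the even Clifford algebras of
these two quadrics are split over $\QQ$. By Swan's theorem \cite{Sw}, for
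every field $F\supseteq\QQ$ the groups $K_*(\bar Q_F)$ and
$K_*(Q^\infty_F)$ are free $K_*(F)$-modules, with bases given by vector
bundles defined over $\QQ$. So the pushforward from $Q^\infty$ to $\bar Q$
is given by an integer matrix $\phi$ that does not depend on $F$.
Localization gives an exact sequence
\[
0\to\coker\phi\otimes F^\times\to K_1(Q_F)\to\ker\phi\to0.
\]
Here $\coker\phi=K_0(Q_{\mathbb C})=\ZZ$, since $Q_{\mathbb C}$ is an
affine bundle over $\Aff^{n/2}\setminus0$. Thus $K_1(Q_K)$ is generated by
$K^\times$ and the image of $K_1(Q_\QQ)$.

An invertible matrix over $Q_F$ defines a map from the suspension of $Q_F$
to $B\GL$. The $n$-th Chern class in algebraic cobordism therefore gives
\[
\gamma_F\colon K_1(Q_F)\to\MGL^{2n-1,n}(Q_F)\to\pi_0\Gamma_{-1}M=k_1(F),
\]
where the second map uses the equivalence $E\wedge\chi$. The map
$\gamma_F$ is additive, because products vanish on a suspension. It kills
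$F^\times$, because $\MGL^{2n-1,n}(F)=0$.

For $F=\QQ$, realization identifies $k_1(\QQ)$ with
$\widetilde{\MO}{}^n(S^n)=H^n(S^n;\FF_2)$ by Lemma \ref{lem:MGL}. It turns
$\gamma_\QQ$ into the Stiefel--Whitney class $w_n$ of the real bundle on
$S^n$ clutched by the matrix. This class vanishes for $n>8$ \cite{Mi58}.
Hence $\gamma_\QQ=0$, and so $\gamma_K=0$.

On the other hand, the top Chern class is the Euler class. So for an
$n\times n$ matrix it is, up to sign, the pullback of the generator of
$\MGL^{2n-1,n}(\Aff^n\setminus0)$ along the first row. By Lemma
\ref{lem:iso}(a), a matrix with first row $x$ would have
$\gamma_K=\lambda\ne0$.
\end{proof}

\section{Appendix: proof of Theorem \ref{theoC}}\label{app}
Let $\Sph_j=\Tot_j(H\FF_2^{\wedge\bullet+1})$. This is a commutative ring
spectrum, and the kernel of $\pi_0\Sph_j\to\FF_2$ is nilpotent. The class
$U$ survives to $E_{j+1}$ if and only if it lifts to $\Sph_j^0(\Theta)$,
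that is, if and only if $nL$ is $\Sph_j$-orientable over $\RP^r$. The
integers $n$ with this property form a subgroup of $\ZZ$. It contains a
power of $2$, since $2^lL$ is trivial for large $l$. So $\kappa$ depends
only on $a$ and $j$, and we may assume $n=2^a$.

Monotonicity in $j$ is clear. The Hurwitz--Radon matrices trivialize $nL$
over $\RP^{\rho(n)-1}$, so $\kappa\ge\rho(n)-1$.

\subsection*{Parts (i) and (iii)}
Part (i) follows from $\mathrm{Sq}\,U=(1+w_1(L))^{-n}U$.

The Thom diagonal gives a pairing
$D\Theta_{n,r}\wedge D\Theta_{n,r}\to D\Theta_{2n,r}$. For even $n$ it is
homotopy commutative, because $nL$ has a complex structure. If $U$ survives
to $E_e$ with $e\ge2$, then $d_e(U^2)=2U\,d_eU=0$. So
$\kappa(2n,j+1)\ge\kappa(n,j)$ for even $n$, and (iii) follows from (i).

\subsection*{Part (ii)}
We use the following facts from \cite{Ad60}. The group
$\Ext^2(\FF_2,\FF_2)$ has the basis $h_ih_l$ with $i\le l\ne i+1$. We have
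$h_0h_ih_l\ne0$ for $2\le i\le l-2$. Finally, $d_2h_a\ne0$ for $a\ge4$.

Let $r=n/2$. By (iii), $d_2U$ vanishes after collapsing the bottom cell.
So it is a multiple of $h_0h_{a-1}$ on that cell. The next cell is
attached by a map of degree $2$, so this class is zero. Hence
$\kappa(n,2)\ge n/2$.

The Kahn--Priddy map $\Sigma^\infty\RP^{n-1}\to S^0$ \cite{KP} raises Adams
filtration by one and sends the top homology class $\epsilon$ to $h_a$.
Hence $d_2\epsilon\ne0$. If $U$ survived to $E_3$ for $r=n/2+1$, then
$d_2\epsilon$ would come from the group $\Ext^2$ of $\RP^{n/2-3}$ in stem
$n-2$.

Filter this group by cells. The only candidates are the classes
$h_ih_{a-1}$ on the cell of dimension $n/2-2^i$, with $2\le i\le a-3$.
That dimension is even, so each candidate has the nonzero boundary
$h_0h_ih_{a-1}$ on the next lower cell. The group is therefore zero, a
contradiction.

\subsection*{Part (v)}
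For $a\le3$ this follows from (i). Let $a\ge4$ and $r=\rho(n)$. The
attaching map of the top cell of $D\Theta$ has $2$-power order, and it is
essential by \cite{Ad62}. So some $d_eU$ is nonzero. It suffices to show
that $E_2^{e,e-1}=0$ for $e\ge a+2$.

The cell of dimension $-l$ contributes $\Ext^e(\FF_2,\FF_2)$ in stem
$l-1$. For $l=1$ this is $h_0^e$, which has the nonzero boundary
$h_0^{e+1}$ on the next lower cell. The other stems lie between $1$ and
$\rho(n)-1$. By \cite{Ad66}, $\Ext^e(\FF_2,\FF_2)$ vanishes in positive
stems $<2e-3$, and in positive stems $<2e-1$ if $e\equiv1\pmod4$. This
suffices, since $\rho(n)-1\le2a$ unless $a\equiv3\pmod4$, in which case
$\rho(n)-1=2a+1$.

\subsection*{Part (iv)}
Suppose that $U$ survives to $E_{j+1}$ for $r=2b$. We use Brown--Peterson
cohomology at the prime $2$, with the notation of \cite{Ra}. Put
$J=(2,v_1,v_2,\dots)$, and recall that
\[
\BP^*(\RP^{2b})=\BP^*[y]/([2](y),y^{b+1}).
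\]
The Koszul complex shows that the Adams $E_2$-term for $\BP^*(\Theta)$ is
\[
\FF_2[v_0,v_1,\dots][y]\Big/\Bigl(y^{b+1},\ \sum_iv_iy^{2^i}\Bigr).
\]
For $(\BP\wedge\BP)^*(\Theta)$ one adjoins $t_1,t_2,\dots$. Both spectral
sequences lie in even degrees and collapse, and the Adams filtration is
the $J$-adic one.

Lift $U$ to $\Sph_j^0(\Theta)$. By the collapse, the image of this lift in
$(\BP\wedge\Sph_{j-1})^0(\Theta)$ comes from a Thom class
$u\in\BP^0(\Theta)$. It follows that $\eta_Lu\equiv\eta_Ru\pmod{J^j}$.
Write $u$ as a unit $f\in\BP^0(\RP^{2b})$ times the standard Thom class of
the complex bundle $-\frac n2(L\otimes\mathbb C)$. With the power series
$g=\eta_R(y)/y$, we get
\[
\eta_R(f)\equiv\eta_L(f)\,g^{n/2}\pmod{J^j}.
\]

Now set the left coefficients $v_2,v_3,\dots$ equal to zero. The associated
graded of the ideal $(y)$ becomes
$y\,\FF_2[v_1,t_1,t_2,\dots][y]/(y^{b+1})$, on which $v_0$ acts as $v_1y$.

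The element $\sigma=[2](y)/y$ is the transfer of $1$ along the double
cover, so $\eta_L\sigma=\eta_R\sigma$. Modulo $v_2,v_3,\dots$, the element
$2^{e-1}(\sigma-2)$ has leading term $(v_1y)^e$. So $1$ and $\sigma$
generate the degree $0$ part of $\BP^*(\RP^{2b})/(v_2,v_3,\dots)$. After
multiplying $f$ by a unit of $\ZZ_{(2)}[\sigma]$, we may thus assume that
$\eta_L(f)$ reduces to $1$. Then $f-1\in(y)$ and
\begin{equation}\label{cong}
\eta_R(f-1)\equiv g^{n/2}-1\pmod{J^j}.
\end{equation}

The associated graded of $(y)\subset\BP^*(\RP^{2b})$ is
$y\,\FF_2[v_1,v_2,\dots][y]/(y^{b+1})$. We have
$\eta_Rv_i\equiv\sum_lv_lt_{i-l}^{2^l}\pmod{J^2}$, with $t_0=1$. So on
associated graded groups $\eta_R$ is the map
\[
y\mapsto y+t_1y^2+O(y^4),\qquad v_i\mapsto v_1(t_{i-1}^2+yt_i).
\]
Looking at the lowest power of $y$ shows that this map is injective. It
also shows:
\begin{itemize}
\item[$(\dagger)$] For a nonzero element of filtration $e$ in the image,
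the coefficient of the lowest power of $y$ is $v_1^e$ times a polynomial
of degree at most $e$ in the variables $t_1^2,t_2^2,\dots$.
\end{itemize}
By \eqref{cong} and injectivity, if $g^{n/2}-1$ has filtration exactly
$j-1$, then its leading term lies in the image.

Let $j\le2^{a-j-1}$ and take $b=2^{a-j}+j-1<2^{a-j+1}$. Expand
$(1+(g-1))^{n/2}$. Among the binomial coefficients $\binom{n/2}{l}$ with
$1\le l\le b$, the one with $l=2^{a-j}$ has $2$-adic valuation $j-1$, and
all others have larger valuation. So the leading term of $g^{n/2}-1$ is
$v_1^{j-1}t_1^{2^{a-j}}y^b$. This violates $(\dagger)$, because
$2^{a-j-1}>j-1$. Hence $\kappa(n,j)\le2b-1$, which is the first bound.

Finally let $n=32$, $j=3$ and $b=8$. The term with $l=8$ vanishes, because
$2y^8=0$. So the leading term of $g^{16}-1$ comes from $l=4$ and equals
$v_1^2t_1^4y^6$. Subtracting the image of $v_2^2y^6$ leaves
$v_1^2(t_2^2+t_1^6)y^8$, which violates $(\dagger)$. Hence
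$\kappa(32,3)\le15$.\qed

\begin{thebibliography}{99}
\bibitem{Ad60} J.~F. Adams, \emph{On the non-existence of elements of Hopf
invariant one}, Ann. of Math. 72 (1960).
\bibitem{Ad62} J.~F. Adams, \emph{Vector fields on spheres}, Ann. of Math.
75 (1962).
\bibitem{Ad66} J.~F. Adams, \emph{A periodicity theorem in homological
algebra}, Proc. Cambridge Philos. Soc. 62 (1966).
\bibitem{An} A. Ananyevskiy, \emph{On the push-forwards for motivic
cohomology theories with invertible stable Hopf element}, Manuscripta
Math. 150 (2016).
\bibitem{AF} A. Ananyevskiy and J. Fasel, \emph{The vector fields problem
on smooth affine quadrics}, arXiv:2611.35285.
\bibitem{AL} A. Ananyevskiy and M. Levine, \emph{Combing a hedgehog over a
field}, Algebra Number Theory 19 (2025), 2409--2431.
\bibitem{ABH} A. Asok, T. Bachmann and M.~J. Hopkins, \emph{On
$\PP^1$-stabilization in unstable motivic homotopy theory},
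arXiv:2306.04631.
\bibitem{AHW} A. Asok, M. Hoyois and M. Wendt, \emph{Affine
representability results in $\Aff^1$-homotopy theory, I: vector bundles},
Duke Math. J. 166 (2017).
\bibitem{At} M.~F. Atiyah, \emph{Thom complexes}, Proc. London Math. Soc.
11 (1961).
\bibitem{BO} T. Bachmann and P.~A. {\O}stv{\ae}r, \emph{Topological models
for stable motivic invariants of regular number rings}, Forum Math. Sigma
10 (2022).
\bibitem{GW} S. Gant and B. Williams, \emph{Motivic homotopy groups of
spheres and free summands of stably free modules}, arXiv:2510.10033.
\bibitem{Ho15} M. Hoyois, \emph{From algebraic cobordism to motivic
cohomology}, J. Reine Angew. Math. 702 (2015).
\bibitem{Ho17} M. Hoyois, \emph{The six operations in equivariant motivic
homotopy theory}, Adv. Math. 305 (2017).
\bibitem{Ja} I.~M. James, \emph{The topology of Stiefel manifolds},
Cambridge University Press, 1976.
\bibitem{KP} D.~S. Kahn and S.~B. Priddy, \emph{Applications of the
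transfer to stable homotopy theory}, Bull. Amer. Math. Soc. 78 (1972).
\bibitem{Ma} L. Mantovani, \emph{Localizations and completions of stable
$\infty$-categories}, Rend. Semin. Mat. Univ. Padova 151 (2024).
\bibitem{Mi58} J. Milnor, \emph{Some consequences of a theorem of Bott},
Ann. of Math. 68 (1958).
\bibitem{Mi65} J. Milnor, \emph{On the Stiefel--Whitney numbers of complex
manifolds and of spin manifolds}, Topology 3 (1965).
\bibitem{Mo} F. Morel, \emph{$\Aff^1$-algebraic topology over a field},
Lecture Notes in Math. 2052, Springer, 2012.
\bibitem{Mu1} P. M\"uller, \emph{Explicitly combing hedgehogs over fields
of Stufe $4$}, arXiv:2605.15452.
\bibitem{Mu2} P. M\"uller, \emph{Explicit unimodular completions on
algebraic spheres}, arXiv:2612.45224.
\bibitem{OVV} D. Orlov, A. Vishik and V. Voevodsky, \emph{An exact sequence
for $K_*^M/2$ with applications to quadratic forms}, Ann. of Math. 165
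(2007).
\bibitem{Ra} D.~C. Ravenel, \emph{Complex cobordism and stable homotopy
groups of spheres}, Academic Press, 1986.
\bibitem{SW} N.~E. Steenrod and J.~H.~C. Whitehead, \emph{Vector fields on
the $n$-sphere}, Proc. Nat. Acad. Sci. USA 37 (1951).
\bibitem{Sw} R.~G. Swan, \emph{$K$-theory of quadric hypersurfaces}, Ann.
of Math. 122 (1985).
\bibitem{Ta} F. Tanania, \emph{Real isotropic motivic spectra},
arXiv:2511.22560.
\bibitem{Vi} A. Vishik, \emph{Isotropic motives}, J. Inst. Math. Jussieu 21
(2022), arXiv:1904.09263.
\end{thebibliography}
\end{document}
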